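\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
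\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\hgt}{ht}

\title{K-stability of smooth complete intersections of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth Fano complete intersection of codimension $c$ whose equations have degree at least $3c+10$ is K-stable, whatever its dimension and Fano index. In the same range of degrees, we determine which log smooth pairs on projective space are K-semistable.
\end{abstract}

\maketitle

\section{Introduction}

A complex Fano manifold has a K\"ahler--Einstein metric exactly when it is K-polystable. This condition is hard to check, even for the most familiar Fano manifolds. The following folklore statement combines \cite[Conjectures 1.1 and 1.2]{CDG}; its hypersurface case is \cite[Problem 6]{XZ}.

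\begin{conjecture}\label{conj}
Apart from projective spaces and quadrics, all smooth Fano complete intersections are K-stable.
\end{conjecture}

For hypersurfaces of dimension $n$, degree $d$ and Fano index $\iota$, the conjecture was proved for $\iota=1$ by Fujita \cite{Fuj}, and for $\iota=2$ or $n\ge\iota^3$ by Abban and Zhuang \cite{AZ1,AZ2}. A recent preprint of K.~Liu and H.~Xu \cite{LX} treats cubics, quartics and the range $n\le 2d$. It also reports proofs for cubics by Kong--Shen--Zhao--Zhao and by Pan--Wu.

In codimension $c\ge2$, the conjecture is known for intersections of two quadrics \cite{AGP}, for threefolds \cite{Zhu1,AZ2}, and in index one when $n\ge10c$ \cite{Zhu1}. Campo, DeVleming and Duarte Guerreiro \cite{CDG} proved it for the \emph{general} member of every family, using cyclic covers and the openness of K-stability; see also \cite{Hu}.

Our main result concerns \emph{every} smooth member, and puts no condition on the dimension or the index.

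\begin{theorem}\label{thm:main}
Let $X\subset\bP^{n+c}$ be a smooth Fano complete intersection of type $(d_1,\dots,d_c)$. If $d_j\ge 3c+10$ for all $j$, then $X$ is K-stable. In particular, $X$ admits a K\"ahler--Einstein metric.
\end{theorem}

This falls short of Conjecture \ref{conj}: our estimates do not reach equations whose degree is small compared with the codimension. The theorem follows from a statement that allows singularities.

\begin{theorem}\label{thm:center}
Let $X\subset\bP^{n+c}$ be a klt Fano complete intersection with all $d_j\ge3c+10$, and suppose that $\delta(X)\le1$. Then the center of every divisor computing $\delta(X)$ meets the singular locus of $X$.
\end{theorem}

We also obtain a complete criterion for log smooth pairs.

\begin{corollary}\label{cor:pairs}
Let $D_1+\dots+D_c\subset\bP^N$, $N\ge2$, be a simple normal crossing divisor whose components have degrees $d_j\ge3c+10$. Let $b_j\in[0,1)\cap\bQ$, and suppose that $\theta=1-\frac1{N+1}\sum b_jd_j$ is positive. Then $(\bP^N,\sum b_jD_j)$ is K-semistable if and only if $b_j\le1-\theta/d_j$ for all $j$. It is K-stable if $0<b_j<1-\theta/d_j$ for all $j$.
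\end{corollary}

For these degrees, this removes the bound on the Fano index from the theorem on weighted complete intersections in \cite[Theorem 6.1]{CDG}; see Corollary \ref{cor:covers}.

To prove Theorem \ref{thm:center}, we take an optimal degeneration of $X$, as provided by \cite{LXZ}, and extend it to a degeneration of the ambient affine space. The constant vector fields degenerate to commuting derivations. Let $q$ be the rank of the part of their span that is tangent to the limit of $X$. We show that $q\ge1$. If $X$ is smooth along the center, a Koszul argument shows that the ideal generated by the coordinates of the center has log canonical threshold at most $q+1$. Semistability then forces repeated derivatives of most functions to vanish to high order along a valuation computing this threshold. When the degrees are large, this produces more highly vanishing functions than the ring contains.

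Studying the semistable limit instead of $X$ itself is the idea of the moduli continuity method, which is also used in \cite{LX}. Lemma \ref{lem:adjunction} is the Abban--Zhuang adjunction argument \cite{AZ1}, written for cones. Lemma \ref{lem:tail} is a classical inequality for distributions with log-concave tails.

\section{Properties of graded rings and valuations}

We work over $\bC$. In this section and the next, $S=\bigoplus_{k\ge0}S_k$ is a finitely generated graded domain of dimension $\ell$, with $S_0=\bC$ and $S_1\ne0$.

\subsection{Means}
Let $\varphi$ be a real function on a homogeneous basis of $S$, with $|\varphi|\le C\deg$. For a function $\Psi$ on $\mathbb R$, set
\[
\langle\Psi(\varphi)\rangle=\lim_{\varepsilon\to0}\frac{\sum_h\Psi(\varepsilon\varphi(h))\,e^{-\varepsilon\deg h}}{\sum_he^{-\varepsilon\deg h}},\qquad E(\varphi)=\langle\varphi\rangle ,
\]
where $h$ runs through the basis. All such limits are taken along one fixed ultrafilter. For example, $E(\deg)=\ell$.

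A \textbf{filtration} is a function $\varphi$ on the nonzero homogeneous elements, with values in a totally ordered set, whose superlevel sets define subspaces of each $S_k$. Any two filtrations have a common compatible basis. Means of a real filtration are computed in a compatible basis. For nondecreasing $\Psi$, no other basis gives a larger value. If $\varphi$ is multiplicative, the limits exist in the ordinary sense \cite{BC}, and $E(\varphi)/\ell$ is the usual $S$-invariant of $\varphi$.

\begin{lemma}\label{lem:mult}
Let $\varphi\ge0$. Suppose that, for all $k$ and $i$, there are at least as many basis elements of degree $k+d$ with $\varphi\ge i+1$ as there are of degree $k$ with $\varphi\ge i$. Then $E(\varphi)\ge1/d$.
\end{lemma}

\begin{proof}
The set $\{\varphi\ge i\}$ has relative weight at least $e^{-\varepsilon di}$. Sum over $i\ge1$.
\end{proof}

We will use this when multiplication by an element of degree $d$ raises $\varphi$ by at least one.

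\begin{lemma}\label{lem:tail}
Let $\varphi\ge0$ be a linearly bounded multiplicative filtration with mean $\mu=E(\varphi)>0$. Then $\langle(\varphi-t)_+\rangle\le\mu e^{-t/\mu}$ for all $t\ge0$.
\end{lemma}

\begin{proof}
By \cite{BC}, the limiting distribution of $\varphi$ is that of a concave function on the Okounkov cone of $S$, for the probability density proportional to $e^{-\deg}$. By Pr\'ekopa's theorem, the probability $p(t)$ that $\varphi\ge t$ is log-concave in $t$. Since $p(0)=1$, we get $p(t+t')\le p(t)p(t')$. Put $G(t)=\int_t^\infty p=\langle(\varphi-t)_+\rangle$. Integrating in $t'$ gives $G\le-\mu G'$, and $G(0)=\mu$.
\end{proof}

\subsection{Valuations}
From now on $S$ is also normal and Gorenstein, and $\Omega$ is a homogeneous generator of its canonical module. By a \textbf{valuation} we mean a valuation $u$ of $\Frac S$ which is trivial or a positive rational multiple of a divisorial valuation, and which satisfies $u(\sum h_k)=\min u(h_k)$ for $h_k\in S_k$. It may take negative values on $S$. Adding a rational multiple of $\deg$ to $u$ gives another valuation.

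Choose local coordinates $z_1,\dots,z_\ell$ at the generic point of the divisor $(z_1=0)$ defining $u$. We extend $u$ to differential forms using the lattice spanned by $dz_1/z_1,dz_2,\dots,dz_\ell$, and to derivations using the dual lattice. Thus $u(\partial)=\min_h\,(u(\partial h)-u(h))$. Put $A(u)=u(\Omega)$. If $u\ge0$ on $S$, this is the log discrepancy of $u$ on $\Spec S$. We have
\begin{equation}\label{eq:contract}
u(i_\partial\Omega)=u(\partial)+A(u).
\end{equation}
In characteristic zero, the logarithmic lattice of a subfield is a direct summand of the logarithmic lattice of the field. Therefore the order of a form defined over a subfield depends only on the restriction of $u$ to that subfield.

\begin{definition}
Let $\theta>0$, and let $\Delta$ be a nonnegative rational combination of divisors of homogeneous elements. The pair $(S,\Delta)$ is \textbf{$\theta$-semistable} if $A(u)-u(\Delta)\ge\theta E(u)$ for every valuation $u$.
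\end{definition}

Taking $u=\pm\deg$ shows that $\deg\Omega-\deg\Delta=\theta\ell$. Given this equality, the condition is unchanged by adding multiples of $\deg$ to $u$. If $\bC^*$ acts freely in codimension one on $\Spec S$, it is the Fujita--Li valuative criterion for the K-semistability of $(\Proj S,\Delta)$; see \cite{BJ}.

\begin{lemma}\label{lem:adjunction}
Let $0\ne f\in S_d$ with $d\ge\theta$. Suppose that $S'=S/(f)$ is a normal domain with $S'_1\neq 0$, and that $\dv f$ is not a component of $\Delta$. If $(S',\Delta|_{S'})$ is $\theta$-semistable, then so is $(S,\Delta+(1-\theta/d)\dv f)$.
\end{lemma}

\begin{proof}
By adjunction, the required inequality is an equality for $u=\deg$. So we may assume that $u\ge0$. Take a basis $(h_i)$ of $S_k$ compatible with $u$ and $\ord_f$, and write
\[
D=\frac{\ell}{k\dim S_k}\sum_i\dv h_i=a_k\dv f+D',
\]
where $D'$ does not contain $\dv f$. As $k\to\infty$, we have $u(D)\to E(u)$ and $a_k\to1/d$.

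The divisor $D'|_{S'}$ is a combination of basis type divisors of the spaces $S'_{k-id}$. Its degree tends to $\ell-1$, and the contribution of the spaces of bounded degree tends to zero. The uniform estimate for basis type divisors \cite{BJ,AZ1} gives $u'(D'|_{S'})\le(1+o(1))E(u')$, uniformly over the valuations $u'\ge0$ on $S'$. So $(\Spec S',(\Delta+\theta'D')|_{S'})$ is lc for $\theta'<\theta$ and $k\gg0$. By inversion of adjunction \cite{Kaw} and homogeneity, $(\Spec S,\dv f+\Delta+\theta'D')$ is lc. Since $1-\theta/d+\theta'a_k\le1$ for $k\gg0$, we obtain
\[
A(u)-u(\Delta)-(1-\theta/d)u(f)\ge\theta'u(D).
\]
Let $k\to\infty$ and then $\theta'\to\theta$.
\end{proof}

\section{Some results on derivations}

Let $\partial_1,\dots,\partial_\rho$ be commuting derivations of $S$ of degree $-1$ that are linearly independent over $\Frac S$. They are locally nilpotent, so they define an action of $\mathbb G_a^\rho$. This action fixes $\Omega$, because the only units of $S$ are the constants.

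For $h\ne0$, let $\alpha(h)\in\mathbb N^\rho$ be the leading exponent of $\exp(\sum\sigma_i\partial_i)h\in S[\sigma_1,\dots,\sigma_\rho]$ in the graded lexicographic order. Put $\deg_\partial h=|\alpha(h)|$. The means of $\alpha_i$ and $\deg_\partial$ are computed in a basis compatible with the sublevel sets of $\alpha$. For a valuation $u$ and $r\in\bQ$, put
\[
u_r(h)=\min_{\beta\in\mathbb N^\rho}\big(u(\partial^\beta h)-r|\beta|\big).
\]
This is a valuation, since it is the restriction of a Gauss extension of $u$ to $S[\sigma_1,\dots,\sigma_\rho]$. For trivial $u$ and $r=1$ it equals $-\deg_\partial$.

\begin{lemma}\label{lem:degree}
We have $E(\deg_\partial)\le\rho$ and $A(-\deg_\partial)\le-\rho$.
\end{lemma}

\begin{proof}
If $\alpha_i>0$, then $\partial_i$ embeds the graded piece of $S_k$ with exponent $\alpha$ into the graded piece of $S_{k-1}$ with exponent $\alpha-e_i$. So $\{\alpha_i\ge j\}$ has relative weight at most $e^{-\varepsilon j}$, and $E(\alpha_i)\le1$.

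The form $i_{\partial_1}\cdots i_{\partial_\rho}\Omega$ is nonzero and is defined over the field of invariants, on which $u=-\deg_\partial$ is trivial. Hence it has order $0$. Its order is at least $A(u)+\sum u(\partial_i)\ge A(u)+\rho$.
\end{proof}

\begin{lemma}\label{lem:ball}
We have $A(u_r)-E(u_r)\le A(u)-E(u)$. If $\rho=1$ and $b=u(\partial_1)\le r$, then
\[
A(u_r)\le A(u)-(r-b),\qquad E(u_r)\ge E(u)-(r-b)E(\deg_\partial).
\]
\end{lemma}

\begin{proof}
We can pass from $u$ to $u_r$ one derivation at a time, so assume that $\rho=1$. If $b\ge r$, then $u_r=u$. Suppose that $b\le r$. The valuations $u$ and $u_r$ agree on the field of invariants, so they agree on $i_{\partial_1}\Omega$. Since $u_r(\partial_1)\ge r$, the bound on $A(u_r)$ follows from \eqref{eq:contract}.

We also have $u_r(h)\ge u(h)-(r-b)\deg_\partial h$. Averaging over a basis compatible with $u$ and $-\deg_\partial$ gives the bound on $E(u_r)$. The first assertion follows because $E(\deg_\partial)\le1$.
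\end{proof}

The next lemma is the main counting estimate.

\begin{lemma}\label{lem:halving}
For $r\ge0$ and $t\in\mathbb R$, we have
\[
E(u_r)+\frac r2E(\deg_\partial)\le t+2^\rho\langle(u-t)_+\rangle .
\]
\end{lemma}

\begin{proof}
Take a basis compatible with $u_r$ and $\alpha$. For a basis element $h$, put $\beta=\lfloor\alpha(h)/2\rfloor$ and $h'=\partial^\beta h$. Then
\[
\deg h'\le\deg h,\qquad u(h')\ge u_r(h)+\tfrac r2(\deg_\partial h-\rho).
\]
The element $h'$ has leading exponent $\alpha(h)-\beta$, and its leading coefficient is a nonzero multiple of that of $h$.

Fix the class of $\alpha(h)$ modulo $2$. Then $\alpha(h)-\beta$ determines $\alpha(h)$, so the corresponding elements $h'$ are linearly independent. The sum of $(\varepsilon u(h')-t)_+e^{-\varepsilon\deg h'}$ over these elements is therefore at most the same sum over a basis compatible with $u$. Adding over the $2^\rho$ classes gives
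\[
\big\langle(u_r+\tfrac r2\deg_\partial-t)_+\big\rangle\le2^\rho\langle(u-t)_+\rangle .\qedhere
\]
\end{proof}

\section{Optimal degenerations of complete intersections}

We use the following results on the stability threshold.

\begin{theorem}\label{thm:optimal}
Let $X$ be a klt Fano variety that is not K-stable. Then $\delta=\delta(X)\le1$ \cite{BJ}, and some prime divisor over $X$ computes $\delta$ \cite[Theorem 1.2]{LXZ}. Moreover:
\begin{enumerate}
\item For $k$ sufficiently divisible and $D\in|-kK_X|$ general, the pair $(X,\frac{1-\delta}kD)$ is K-semistable \cite[Theorem 1.8]{LXZ}.
\item A divisor computing the stability threshold of a log Fano pair with threshold $1$ induces a special test configuration \cite[Theorem 4.1]{BX}, and its central fiber is K-semistable \cite[Lemma 3.1]{LWX}.
\end{enumerate}
\end{theorem}

We prove Theorem \ref{thm:center} by contradiction, in the following situation.

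\begin{setup}\label{setup}
Let $P=\bC[x_0,\dots,x_{n+c}]$ and $R=P/(f_1,\dots,f_c)$, where $X=\Proj R$ is a klt Fano complete intersection and $d_j=\deg f_j\ge4$. Let $v$ be the order of vanishing along a divisor computing $\delta=\delta(X)\le1$. Assume that its center $Z$ lies in the smooth locus of $X$. Put
\[
\ell=n+c+1,\qquad\iota=\ell-\sum d_j,\qquad s_j=d_j-1,\qquad\theta=\frac{\delta\iota}{n+1}\in(0,1).
\]
\end{setup}

Choose $D=\dv g$ as in Theorem \ref{thm:optimal}, not containing $Z$. Then $v$ computes the threshold of $(X,\frac{1-\delta}kD)$, which is $1$. So $\bar R=\gr_vR$ is finitely generated. It is bigraded by degree and by \textbf{weight}, the value of $v$. Its weight zero part $O$ is the homogeneous coordinate ring of $Z$, and it contains the initial form $\bar g$ of $g$.

The spectrum of the extended Rees algebra of $v$ is a finite cover of a cone over the special test configuration. This cover is \'etale in codimension one, since $\bar R$ is a domain with $\bar R_1\ne0$. So the spectrum is plt along the central fiber $\Spec\bar R$. Its canonical class is trivial, since it is trivial away from this principal prime divisor. By adjunction, $\bar R$ is normal, Gorenstein and klt, and $\bC^*$ acts freely in codimension one on its spectrum. Theorem \ref{thm:optimal} now says that $(\bar R,\frac{1-\delta}k\dv\bar g)$ is $\theta$-semistable.

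\subsection{Extending the degeneration}
Fix bihomogeneous generators $\bar y_i$ of $\bar R$, and bihomogeneous generators $G_l$ of the ideal of their relations. Choose homogeneous $y_i\in P$ whose images in $R$ have initial forms $\bar y_i$. Then the map
\[
\bC[Y_i,F_j]\to P,\qquad Y_i\mapsto y_i,\quad F_j\mapsto f_j,
\]
is surjective. Give $Y_i$ the weight of $\bar y_i$, and give every $F_j$ a rational weight $t>0$. This induces a filtration $w$ on $P$, and $S=\gr_wP$ has a surjection $S/(F_1,\dots,F_c)\to\bar R$. We call $t$ \textbf{admissible} if this surjection is an isomorphism for some choice of the $y_i$.

Equivalently, each $G_l$ extends to a relation in $P$ by adding monomials of larger weight, and monomials of the same weight that involve some $F_j$. This holds for $t\gg0$. Only finitely many monomials can occur, since the degrees of the $G_l$ are bounded. Hence either there is a smallest admissible $t$, or every rational $t>0$ is admissible.

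Let $t$ be admissible, and write $f_j$ also for the image of $F_j$ in $S$. Comparing Hilbert series shows that $f_1,\dots,f_c$ is a regular sequence in $S$. So each $S/(f_1,\dots,f_i)$, $0\le i\le c$, is a normal Gorenstein klt domain. The weight zero part of $S$ is $O$. Applying Lemma \ref{lem:adjunction} $c$ times, we obtain
\begin{equation}\label{eq:ss}
A(u)\ge\theta E(u)+\sum_j\Big(1-\frac\theta{d_j}\Big)u(f_j)\qquad\text{for every valuation $u$ on $S$ with $u\ge0$ on $O$.}
\end{equation}

Let $a$ be the maximum of $w(h)-w(\partial h)$, over all homogeneous $h\in P$ and all constant vector fields $\partial$. By the Leibniz rule, it is attained on one of the generators $y_i,f_j$. Each constant vector field induces a derivation of $S$ of degree $-1$ and weight $-a$. These derivations commute, and they form a nonzero vector space $V$.

\begin{lemma}\label{lem:top}
We have $a=t$. The space $V$ kills $O$, we have $Vf_j\subset O_{s_j}$, and the map
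\begin{equation}\label{eq:jac}
V\otimes\cO_Z\to\bigoplus_j\cO_Z(s_j),\qquad\partial\mapsto(\partial f_j)_j,
\end{equation}
is surjective. Moreover, there is a smallest admissible $t$.
\end{lemma}

\begin{proof}
Some partial derivative of $f_1$ does not vanish on $Z$, so it has weight zero. Thus $a\ge t>0$, and $V$ kills $O$. Suppose that $a>t$. Then $V$ also kills every $f_j$. Take $0\ne\partial\in V$ and apply \eqref{eq:ss} to $-\deg_\partial$. By Lemma \ref{lem:degree} we get $-1\ge-\theta$, which is false. So $a=t$. The map \eqref{eq:jac} is then given by the Jacobian matrix of $X$ along $Z$, which has rank $c$ at every point.

Finally, choose $y_i$ of positive weight. Some derivative of $y_i$ of order $\deg y_i$ is a nonzero constant. Hence $t=a\ge w(y_i)/\deg y_i$, and this bound does not depend on $t$.
\end{proof}

From now on, $t$ is the smallest admissible value. Let $\partial_1,\dots,\partial_\rho\in V$ be a basis for the span of $V$ over $\Frac S$. Since $V$ is commutative, every element of $V$ is a combination of the $\partial_i$ with invariant coefficients. So $\deg_\partial h$ is the largest $j$ such that $\Sym^jV$ does not kill $h$. Put
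\[
q=\rho-c,
\]
which is nonnegative by Lemma \ref{lem:top}. Applying \eqref{eq:ss} and Lemma \ref{lem:degree} to $-\deg_\partial$ gives
\begin{equation}\label{eq:payment}
\frac q\theta+\sum_j\frac1{d_j}\le E(\deg_\partial)\le q+c .
\end{equation}

\begin{proposition}\label{prop:q}
We have $q\ge1$.
\end{proposition}

\begin{proof}
Suppose that $q=0$. The span of $V$ then contains unique rational derivations $\eta_j$ with $\eta_j(f_i)=\delta_{ij}$. They commute, they kill $O$, and they are bihomogeneous of degree $-d_j$.

Let $u$ be the order along a homogeneous prime divisor of $\Spec S$, and choose $x\in O_1$ with $u(x)$ minimal. By \eqref{eq:jac}, the derivation $x^{s_j}\eta_j$ is a combination of elements of $V$ whose coefficients are regular at the center of $u$ on $Z$. So it is regular along the divisor. As $S$ is normal, it follows that $x'^{s_j}\eta_j$ is a derivation of $S$ for every $x'\in O_1$.

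\textit{Case 1: some $\eta_j$ has a pole.} Take $u$ and $x$ as above for a polar divisor. Then $u(x)\ge1$, so $E(u)\ge1$ by Lemma \ref{lem:mult}. We apply Section 3 to the single derivation $\partial=x^{s_j}\eta_j$, which has degree $-1$. Put $r=s_ju(x)$ and $b=u(\partial)\le r-1$. The valuation $u_r$ is nonnegative on $O$ and on every $f_i$. By \eqref{eq:ss} and Lemma \ref{lem:ball},
\[
1-(r-b)\ge\theta\big(E(u)-(r-b)E(\deg_\partial)\big)\ge\theta\big(1-(r-b)\big).
\]
This forces $r-b=1$ and $E(u)=E(\deg_\partial)=1$. Since $u_b=u$, Lemmas \ref{lem:halving} and \ref{lem:tail}, with the parameter $t$ there equal to $\log2$, give $1+b/2\le\log2+1$. But $b\ge s_j-1\ge2$, a contradiction.

\textit{Case 2: every $\eta_j$ is regular.} The $\eta_j$ have negative degree, so they are locally nilpotent. Hence $S=S'[f_1,\dots,f_c]$, where their common kernel $S'$ is bigraded and maps isomorphically to $\bar R$. Choose the $y_i$ again, so that their initial forms lie in $S'$. This does not change $w$. Now each $G_l$ is a relation in $S$, so it extends to a relation in $P$ by adding only monomials of strictly larger weight. This remains true for slightly smaller $t$, contrary to minimality.
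\end{proof}

\section{The ideal generated by the center}

Let $I\subset S$ be the ideal generated by $O_1$. The aim of this section is the following bound, which uses the smoothness of $X$ at every point of $Z$.

\begin{proposition}\label{prop:lct}
We have $\lct(\Spec S;I)\le q+1$.
\end{proposition}

Assume throughout this section that $\lct(\Spec S;I)>q+1$, and put $U=\Spec S\setminus V(I)$. On a klt variety, the log canonical threshold of an ideal is at most the codimension of its zero locus; this follows from \cite[Theorem 18.22]{Kol}. In particular, $\hgt I>2$.

\begin{lemma}\label{lem:vanishing}
For every rank one reflexive sheaf $\cL$ on $\Spec S$, we have $H^i(U,\cL)=0$ for $1\le i\le q$.
\end{lemma}

\begin{proof}
By \cite{BCHM}, there is a small projective birational morphism $\pi\colon W\to\Spec S$ such that the transform $\cL'$ of $\cL$ is $\bQ$-Cartier and $\pi$-ample. The variety $W$ is klt and $\pi$ is crepant. So $R\pi_*\cL'=\cL$ by Kawamata--Viehweg vanishing, and $\cL'$ is Cohen--Macaulay by \cite[Corollary 5.25]{KM}. The ideal $I\cO_W$ has the same threshold as $I$, so its zero locus has codimension at least $q+2$. The local cohomology of $\cL'$ along this locus therefore vanishes in degrees at most $q+1$, and the same holds for $\cL$ along $V(I)$.
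\end{proof}

Let $B\subset S$ be the ring of $V$-invariants, which need not be finitely generated. Let $Q$ be the degree zero part of $\Frac B$. It contains $\bC(Z)$ and has transcendence degree $p=\ell-\rho-1$. Note that $p\ge\dim Z\ge\hgt I-1\ge2$.

Call a prime divisor on a model of $Q$ \textbf{visible} if its valuation is, up to scaling, the restriction of the order along a prime divisor of $\Proj S$. On a given projective model, only finitely many divisors are invisible, and only finitely many visible divisors are missing. Choose a smooth projective model $Y$ that contains all visible divisors and has a morphism to $Z$. We will replace $Y$ by higher models when needed.

Fix $0\ne x\in O_1$, and let $H$ be the pullback to $Y$ of $(x=0)\subset Z$. Since $\hgt I\ge2$, an element $x^k\phi$ with $\phi\in Q$ lies in $B$ exactly when $\dv\phi+kH\ge0$ along the visible divisors. The poles of such $\phi$ along the other divisors are bounded linearly in $k$, because $S$ is finitely generated. Hence
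\[
B=\bigoplus_kH^0(Y,kL),\qquad L=H+(\text{an effective invisible divisor}).
\]
The divisor $L$ is big, and adding an effective invisible divisor on any higher model does not change its volume. Let $\gamma=\langle L^{p-1}\rangle$ be the positive intersection product of \cite{BFJ}. By the differentiability of the volume \cite[Theorem A]{BFJ}, $\gamma$ has degree zero on every invisible divisor. Thus $\gamma\cdot H=\gamma\cdot L=\vol(L)$.

We may assume that the $Q$-span of $V$ is the generic fiber of a locally free quotient $\cF$ of $V\otimes\cO_Y$. Put $\cN=\bigoplus\cO_Y(s_jH)$. The surjection \eqref{eq:jac} gives exact sequences
\[
0\to\cM\to V\otimes\cO_Y\to\cN\to0,\qquad0\to\cK\to\cF\to\cN\to0 .
\]
Here $\cM$ is pulled back from $Z$, and $\cK$ is a quotient of $\cM$ of rank $q$.

\begin{lemma}\label{lem:koszul}
If $\cK'$ is a locally free quotient of $\cK$ on some model $Y$, then $\gamma\cdot\det\cK'\ge0$.
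\end{lemma}

\begin{proof}
Let $q'\le q$ be the rank of $\cK'$, and identify the generic fiber of $\det\cK'$ with $Q$. Pull $\cM$ and $\cN$ back from $Z$ to $U$, where $\cN$ becomes trivial. The map $\bigwedge^{q'}\cM\to\det\cK'$ gives a nonzero map $\psi\colon\bigwedge^{q'}\cM_U\to\Frac S$ of degree zero. Let $\cL$ be the reflexive hull of its image. This is a graded fractional ideal, and it is stable under $V$.

On $U$ we have the exact Koszul complex
\[
0\to\textstyle\bigwedge^{q'}\cM\to\bigwedge^{q'}V\otimes\cO\to\bigwedge^{q'-1}V\otimes\cN\to\dots\to\Sym^{q'}\cN\to0 .
\]
Apply $\mathcal Hom(-,\cL)$ to it. Lemma \ref{lem:vanishing} shows that $\psi$ extends to a map $\bigwedge^{q'}V\otimes\cO\to\cL$, which we may take to have degree zero. So $\cL$ has a nonzero element of degree zero.

The degrees in $\cL$ are bounded below. Applying elements of $V$ as long as possible, and then multiplying by a power of $x$, we obtain $0\ne\phi\in\cL\cap Q$. This is a rational section of $\det\cK'$ with no poles along visible divisors.
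\end{proof}

\begin{lemma}\label{lem:approx}
Let $e=\sum s_j$ and $\eta>0$. On some model $Y$ there is an ample $\bQ$-divisor $G\le L$ such that $G^p$, $G^{p-1}L$ and $G^{p-1}H$ differ from $\vol(L)$ by at most $\eta\vol(L)$, and the minimal slope of $\cK$ with respect to $G$ is at least $-\eta e\vol(L)$.
\end{lemma}

\begin{proof}
Take a Fujita approximation $G$ with $G^p$ close to $\vol(L)$. Then $G^{p-1}L$ is also close to $\vol(L)$, by the orthogonality estimate \cite[Theorem 4.1]{BDPP}.

For a nef class $D$ on a higher model, $\gamma\cdot D$ is the supremum of $G'^{p-1}D$ over the nef classes $G'$ with $G\le G'\le L$ \cite{BFJ}. All mixed intersection numbers of $G$ and $G'$ lie between $G^p$ and $\vol(L)$. Diskant's inequality \cite[Theorem F]{BFJ} then shows that $G-(1-\eta')G'$ is pseudoeffective, where $\eta'$ does not depend on $G'$ and tends to zero as $G^p\to\vol(L)$. So we can arrange that
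\[
(1-\eta)\,\gamma\cdot D\le G^{p-1}D\le\gamma\cdot D\qquad\text{for all nef $D$ on all higher models.}
\]
This applies to $D=H$. It also applies to $D=\det\cK'+eH$ for $\cK'$ as in Lemma \ref{lem:koszul}, since this is the determinant of a quotient of the globally generated bundle $\cF$. Hence $G^{p-1}\cdot\det\cK'\ge-\eta e\vol(L)$. Every torsion-free quotient of $\cK$ gives such a $\cK'$, of the same degree, on a higher model.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lct}]
Take $G$ as in Lemma \ref{lem:approx}, and general $G_1,\dots,G_{p+1}\in|mG|$ with $m$ sufficiently divisible. By \cite{MR}, we may assume that the Harder--Narasimhan filtration of $\cK$ restricts to that of $\cK|_C$, where $C=G_1\cap\dots\cap G_{p-1}$.

We attach a sequence of nonnegative integers to each $0\ne h\in S_k$.
\begin{enumerate}
\item Let $j=\deg_\partial h$. Differentiation gives a map $\Sym^jV\to B_{k-j}$, and so a nonzero section of $\Sym^j\cF^*\otimes\cO((k-j)L)$.
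\item Filter $\Sym^j\cF^*$ lexicographically by the exponents $j_1,\dots,j_c$ of the summands of $\cN^*\subset\cF^*$. The leading term of our section is a section of $\Sym^{j_0}\cK^*\otimes\cO\big((k-j)L-\sum_{l=1}^c j_ls_lH\big)$, where $j_0=j-\sum_{l=1}^c j_l$.
\item Take its successive orders of vanishing $\nu_1,\dots,\nu_{p-1}$ along $G_1\supset G_1\cap G_2\supset\dots\supset C$. This leaves a nonzero section of a vector bundle on $C$.
\end{enumerate}
These integers define a filtration of $S$. Each graded piece of it has two further filtrations $\nu_p$ and $\nu_{p+1}$, given by divisibility by the disjoint divisors $G_p|_C$ and $G_{p+1}|_C$. Choose a basis of each piece compatible with both.

Multiplication by $f_l$ is injective on the graded pieces and raises $j_l$ by one. Multiplication by the element of $B_m$ with divisor $G_i+m(L-G)$ is also injective on them, and raises $\nu_i$ by at least one. By Lemma \ref{lem:mult},
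\[
E(j_l)\ge\frac1{d_l}\quad(1\le l\le c),\qquad E(\nu_i)\ge\frac1m\quad(1\le i\le p+1).
\]
A vector bundle on $C$ with a nonzero section has nonnegative maximal slope. So each basis element satisfies
\[
m\,G^p\sum_{i=1}^{p+1}\nu_i\le(k-j)\,G^{p-1}L-\sum_{l=1}^cj_ls_l\,G^{p-1}H+j_0\,\eta e\vol(L).
\]
Take means and let $\eta\to0$. We obtain $p+1\le\ell-E(\deg_\partial)-\sum s_l/d_l$, that is,
\[
E(\deg_\partial)\le q+\sum_l\frac1{d_l}.
\]
Since $q\ge1$ and $\theta<1$, this contradicts \eqref{eq:payment}.
\end{proof}

\section{K-stability of smooth complete intersections}

\begin{proof}[Proof of Theorem \ref{thm:center}]
Suppose that the statement fails, so that we are in Setup \ref{setup}. Put
\[
s=\min s_j\ge3c+9,\qquad y=\frac1\theta-1>0.
\]
By \eqref{eq:payment},
\begin{equation}\label{eq:qy}
E(\deg_\partial)>q(1+y),\qquad y<\frac cq.
\end{equation}
Let $u\ge0$ be a valuation computing $\lambda=\lct(\Spec S;I)$, normalized by $u(I)=1$. Then $A(u)=\lambda\le q+1$ by Proposition \ref{prop:lct}.

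If $J$ is generated by a regular sequence of $i$ elements of $O_1$, then $u\ge\ord_J$, and $\gr_JS$ is a polynomial ring in $i$ variables over $S/J$. Hence
\begin{equation}\label{eq:gamma}
E(\ord_J)=i,\qquad\langle e^{\ord_J/2}\rangle=2^i .
\end{equation}
Since $S$ is Cohen--Macaulay, we may take $i=\hgt I\ge\lambda$. Together with \eqref{eq:ss}, this gives
\begin{equation}\label{eq:Eu}
\lambda\le E(u)\le\lambda(1+y).
\end{equation}

\textit{Step 1: the mean of $u_s$.} We have $\partial_if_j\in I^s$, and the higher derivatives of $f_j$ vanish. So $u_s$ is nonnegative on the $f_j$, and also on $O$. By \eqref{eq:ss} and Lemma \ref{lem:ball},
\[
\theta E(u_s)\le A(u_s)\le E(u_s)+\lambda-E(u).
\]
Since $E(u)\ge\lambda$, it follows that
\begin{equation}\label{eq:Eus}
E(u_s)\ge E(u)-\lambda .
\end{equation}

\textit{Step 2: the tail of $u$.} Now let $i=\max\{0,\lceil\lambda\rceil-2\}\le q-1$, and let $J$ be generated by $i$ general elements of $O_1$. If $i>0$, then $i\le\hgt I-2\le\dim Z-1$. By Bertini's theorems, $V(J)$ is irreducible and generically reduced. It is also Cohen--Macaulay, so $\gr_JS$ is a domain.

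The difference $\nu=u-\ord_J$ defines a nonnegative multiplicative filtration on $\gr_JS$. Its distribution is computed in a basis of $S$ compatible with $u$ and $\ord_J$. By \eqref{eq:Eu}, its mean $\mu=E(u)-i$ satisfies
\[
0<\mu\le2+(q+1)y.
\]
Put $t_1=\mu\rho\log2$ and $t_2=2(\rho+i)\log2-2$. Lemma \ref{lem:tail} gives $2^\rho\langle(\nu-t_1)_+\rangle\le\mu$. The inequality $z_+\le2e^{z/2-1}$ and \eqref{eq:gamma} give $2^\rho\langle(\ord_J-t_2)_+\rangle\le2$. Lemma \ref{lem:halving}, with parameters $s$ and $t_1+t_2$, now gives
\[
E(u_s)+\frac s2E(\deg_\partial)\le\mu(1+\rho\log2)+2(\rho+i)\log2 .
\]
If $i=0$, we use the parameter $t_1$ instead, and the last term is absent.

\textit{Step 3: conclusion.} We substitute \eqref{eq:Eus} and \eqref{eq:qy}, and use $2\log2<1.39$. If $q=1$, then $i=0$, and
\[
s(1+y)<4+1.39\,(c+1)(2+2y).
\]
So $s<2.78\,c+6.78$. If $q\ge2$, we get
\[
s<\frac{2(q+1)+0.78\,(q-1)}q+1.39\,\frac{(q+c)\big(4+(q+1)y\big)}{q(1+y)} .
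\]
The first fraction is at most $3.39$. The second is monotone in $y$. Its values at $y=0$ and $y=c/q$ are $4+4c/q$ and $4+c+c/q$, and both are at most $2c+4$. So $s<2.78\,c+8.95$. In both cases this contradicts $s\ge3c+9$.
\end{proof}

Theorem \ref{thm:main} follows from Theorems \ref{thm:optimal} and \ref{thm:center}. We finish with the applications to pairs and to covers.

\begin{proof}[Proof of Corollary \ref{cor:pairs}]
Write $D_j=\dv f_j$, and regard $\theta$ as an affine function of $b=(b_j)$. For a valuation $u$ on $\bC[x_0,\dots,x_N]$, the quantity
\[
\beta_u(b)=A(u)-\sum b_ju(f_j)-\theta E(u)
\]
is affine in $b$. For $u=\ord_{D_j}$ it equals $1-b_j-\theta/d_j$, which proves necessity.

For sufficiency, it is enough to show that $\beta_u\ge0$ at the vertices of the polytope
\[
\Pi=\{b:\ \theta\ge0,\ \ 0\le b_j\le1-\theta/d_j\ \text{ for all }j\}.
\]
At a vertex with $\theta=0$, this holds because the pair is log canonical. At any other vertex, there is a set $T$ such that $b_j=1-\theta/d_j$ for $j\in T$ and $b_j=0$ otherwise. Then
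\[
\theta\,(N+1-|T|)=N+1-\sum_{j\in T}d_j .
\]
Since $0<\theta\le1$, both sides are positive. So $\bigcap_{j\in T}D_j$ is either $\bP^N$ or a smooth Fano complete intersection, and it is K-semistable by Theorem \ref{thm:main}. Its coordinate ring is $\theta$-semistable, and Lemma \ref{lem:adjunction} gives $\beta_u\ge0$.

Finally, suppose that the pair is not K-stable at an interior point of $\Pi$. Then some divisor over $\bP^N$ gives a valuation $u$ for which $\beta_u$ vanishes at this point. Since $\beta_u$ is affine and nonnegative on $\Pi$, it vanishes identically. From $\beta_u(0)=0$ and the K-polystability of $\bP^N$, we see that $u$ comes from a nontrivial one-parameter subgroup of $\mathrm{PGL}_{N+1}$. The coefficient of $b_1$ in $\beta_u$ is a nonzero multiple of the Hilbert--Mumford weight of $f_1$, so this weight is zero. This contradicts the GIT stability of smooth hypersurfaces \cite[Proposition 4.2]{MFK}.
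\end{proof}

\begin{corollary}\label{cor:covers}
Let $f_1,\dots,f_c\in\bC[x_0,\dots,x_n]$, $n\ge2$, define smooth hypersurfaces of degrees $d_j\ge3c+10$ whose sum has simple normal crossings. Let $a_j$ be a proper divisor of $d_j$. If the weighted complete intersection
\[
X=\big(f_j+x_{n+j}^{d_j/a_j}=0,\ \ 1\le j\le c\big)\subset\bP(1^{n+1},a_1,\dots,a_c)
\]
is Fano, then it is K-polystable, whatever its Fano index.
\end{corollary}

\begin{proof}
The variety $X$ is a crepant Galois cover of the log Fano pair $(\bP^n,\sum(1-a_j/d_j)\dv f_j)$. Since $a_j\ge1>\theta$, this pair is K-stable by Corollary \ref{cor:pairs}. K-polystability passes to crepant finite Galois covers \cite{LZ,Zhu2}.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[AZ22]{AZ1} H.~Abban and Z.~Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022).

\bibitem[AZ23]{AZ2} H.~Abban and Z.~Zhuang, \emph{Seshadri constants and K-stability of Fano manifolds}, Duke Math. J. \textbf{172} (2023).

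\bibitem[AGP06]{AGP} C.~Arezzo, A.~Ghigi and G.~P.~Pirola, \emph{Symmetries, quotients and K\"ahler--Einstein metrics}, J. Reine Angew. Math. \textbf{591} (2006).

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BJ20]{BJ} H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).

\bibitem[BX19]{BX} H.~Blum and C.~Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. \textbf{190} (2019).

\bibitem[BC11]{BC} S.~Boucksom and H.~Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. \textbf{147} (2011).

\bibitem[BDPP13]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

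\bibitem[BFJ09]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009).

\bibitem[CDG26]{CDG} L.~Campo, K.~DeVleming and T.~Duarte Guerreiro, \emph{K-stability of complete intersections}, arXiv:2608.09293.

\bibitem[Fuj19]{Fuj} K.~Fujita, \emph{K-stability of Fano manifolds with not small alpha invariants}, J. Inst. Math. Jussieu \textbf{18} (2019).

\bibitem[Hu26]{Hu} Y.~Hu, \emph{K-stability of a class of smooth Fano complete intersections}, arXiv:2610.03311.

\bibitem[Kaw07]{Kaw} M.~Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. \textbf{167} (2007).

\bibitem[Kol92]{Kol} J.~Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque \textbf{211} (1992).

\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

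\bibitem[LWX21]{LWX} C.~Li, X.~Wang and C.~Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem[LX26]{LX} K.~Liu and H.~Xu, \emph{K\"ahler--Einstein metrics on quartic hypersurfaces}, arXiv:2611.38927.

\bibitem[LXZ22]{LXZ} Y.~Liu, C.~Xu and Z.~Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022).

\bibitem[LZ22]{LZ} Y.~Liu and Z.~Zhu, \emph{Equivariant K-stability under finite group action}, Internat. J. Math. \textbf{33} (2022).

\bibitem[MR82]{MR} V.~B.~Mehta and A.~Ramanathan, \emph{Semistable sheaves on projective varieties and their restriction to curves}, Math. Ann. \textbf{258} (1982).

\bibitem[MFK94]{MFK} D.~Mumford, J.~Fogarty and F.~Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.

\bibitem[XZ26]{XZ} C.~Xu and Z.~Zhuang, \emph{Open problems in K-stability of Fano varieties}, arXiv:2601.15576.

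\bibitem[Zhu20]{Zhu1} Z.~Zhuang, \emph{Birational superrigidity and K-stability of Fano complete intersections of index 1}, Duke Math. J. \textbf{169} (2020).

\bibitem[Zhu21]{Zhu2} Z.~Zhuang, \emph{Equivariant K-stability and optimal destabilization}, Invent. Math. \textbf{226} (2021).

\end{thebibliography}

\end{document}
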